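\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\CK}{\mathcal K}
\newcommand{\CS}{\mathcal S}
\newcommand{\CF}{\mathcal F}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CL}{\mathcal L}
\newcommand{\CV}{\mathcal V}
\newcommand{\Lb}{L^{\bullet}}
\newcommand{\Lp}{L^{\bullet-p}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[A test charge in a Newtonian Coulomb plasma]{Landau and Lenard--Balescu Diffusion of a Test Charge in a Newtonian Coulomb Plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}

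\begin{abstract}
A charged particle in a plasma is expected to feel friction and velocity diffusion on a time scale that contains the Coulomb logarithm.

We derive this from Newton's equations for a test charge that relaxes much faster than the plasma itself. All particles interact, only the initial data are random, and the Coulomb potential is smoothed at short distances but neither truncated nor screened. On arbitrary multiples of the relaxation time, which may be a power of the density, the velocity converges to a diffusion. The limit is the linear Landau diffusion if the Debye length diverges, and the linear Lenard--Balescu diffusion if it is fixed. For a heavy test charge we obtain Chandrasekhar's friction law.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

\subsection{Slow variables and logarithmic clocks}
The finite systems scheme of Cox and Greven \cite{CG} describes a slow variable driven by many fast ones. One freezes the slow variable, averages its drift and its quadratic variation over the equilibrium of the fast ones, and chooses a clock on which these averages are of order one.

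D\"oring, Klenke and Mytnik \cite{DKM} carried this out in a borderline case. The jump measure of infinite rate mutually catalytic branching has a tail of order $x^{-2}$, so all dyadic ranges of jump sizes contribute equally to the quadratic variation. Their idea is to divide the usual clock $N$ by the number of ranges. On the time scale $N/\log N$ no single range matters, and the semimartingale characteristics converge to those of a diffusion.

Rutherford scattering has the same tail. A charge passing at distance $b$ gives a kick of order $1/b$, and such passages have frequency $b\,db$. The number of dyadic ranges is known here as the Coulomb logarithm. The analogy with \cite{DKM} suggests a diffusion limit in this situation. The main difficulty is that a Hamiltonian system comes with no martingales.

\subsection{The test particle problem}
Landau \cite{Lan} and Chandrasekhar \cite{Cha} predicted that a particle in a gas with Coulomb or gravitational forces obeys a Fokker--Planck equation. They cut off large distances by hand. Lenard \cite{Len}, Balescu \cite{Bal}, and Rostoker and Rosenbluth \cite{RR} argued that in a plasma the collective response provides the cutoff, at the Debye length. The problem is to derive these equations from Newton's laws. Formal derivations and conjectures are collected in \cite{NSV,NVW}.

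For a frozen environment with short range correlations, the velocity diffusion was derived by Kesten and Papanicolaou \cite{KP} and by D\"urr, Goldstein and Lebowitz \cite{DGL}. Bodineau and Le Bris \cite{BLB} obtained friction and diffusion in a gas whose particles do not interact with each other. Le Bihan \cite{LB} derived the linearized Landau equation, including a Coulomb logarithm, for truncated power law potentials. Collective screening is absent from these limits.

In an interacting mean field gas, Duerinckx and Saint-Raymond \cite{DSR} identified the Lenard--Balescu operator as a small correction, on times much shorter than the relaxation time. Duerinckx and Le Bihan \cite{DLB} reached the relaxation time for a simplified hierarchy. H\"ofer and Winter \cite{HW} proved the slowing down of a fast charge for the Vlasov equation with a screened potential. We know of no published derivation on the relaxation time scale from an interacting particle system with collective screening.

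\subsection{The plasma and the test charge}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. On the torus $\TT=(\R/L\mathbb Z)^3$ let
\[
\Phi(x)=L^{-3}\sum_{k\in\CK}\hat\Phi(k)e^{ik\cdot x},\qquad \hat\Phi(k)=\frac{\chi(|k|)}{|k|^2},\qquad
\CK=\Big\{k\in\tfrac{2\pi}L\mathbb Z^3:\ 0<|k|\le1\Big\}.
\]
This is the Coulomb potential with a neutralizing background and the usual cutoff at large wave numbers.

The plasma consists of $n=NL^3$ particles of unit mass and squared charge $1/(N\lambda^2)$. Thus $N$ is the density and $\lambda\ge1$ is the Debye length. The test particle has mass $m>0$, and its charge is $Z>0$ times that of a plasma particle. With $\ve=Z/(N\lambda^2)$, Newton's equations read
\begin{equation}\label{newton}
\ddot Y_j=-\frac1{N\lambda^2}\sum_{l=1}^n\nabla\Phi(Y_j-Y_l)-\ve\nabla\Phi(Y_j-x),\qquad
m\ddot x=-\ve\sum_{j=1}^n\nabla\Phi(x-Y_j).
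\end{equation}
The initial positions $y_j$ and velocities $w_j$ are all independent. The $y_j$ are uniform on $\TT$, and the $w_j$ have the standard Gaussian density $g$. We lift the path $x_t$ of the test particle to $\R^3$, write $v_t=\dot x_t$, and fix $x_0=0$ and $v_0\neq0$.

Define
\begin{equation}\label{clock}
\ell=1+\log\lambda,\qquad T=\frac{m^2}{(1+m)Z^2}\,\frac{N\lambda^4}{\ell},\qquad \theta=\frac1{1+m}.
\end{equation}
For a fixed number $p$ we consider sequences of parameters such that
\begin{equation}\label{regime}
T\to\infty,\qquad \theta\to\theta_*\in[0,1],\qquad \lambda\le T^{1/1000},\qquad L=T^p,\qquad \delta:=\ve+N^{-1/2}\le L^{-p}.
\end{equation}
There are three kinds of examples, and in each $T$ can be a small power of $N$:
\begin{itemize}
\item[(a)] $Z=1$ and $m\to0$, a light particle among heavy ones ($\theta_*=1$);
\item[(b)] $m$ fixed and $Z\to\infty$, a highly charged impurity ($0<\theta_*<1$);
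\item[(c)] $m\to\infty$ and $Z\to\infty$, a heavy grain ($\theta_*=0$).
\end{itemize}

\subsection{Our Results}
For a matrix field $A$ on $\R^3$, let $V$ be the diffusion started at $v_0$ with generator
\begin{equation}\label{gen}
\CL\varphi=\theta_*\dv(A\nabla\varphi)-(1-\theta_*)\,Av\cdot\nabla\varphi ,
\end{equation}
and let $X_t=\int_0^tV_s\,ds$. We write $\hat z=z/|z|$.

\begin{thm}\label{T1}
There is an absolute constant $p_0$ with the following property. Assume \eqref{regime} with $p\ge p_0$, and assume that $\lambda\to\infty$. Then
\begin{equation}\label{conv}
\big(T^{-1}x_{Tt},\,v_{Tt}\big)_{t\ge0}\Longrightarrow(X_t,V_t)_{t\ge0}
\end{equation}
weakly in $C([0,\infty),\R^6)$, where $A$ is the Landau matrix
\[
A_\infty(v)=\frac1{8\pi}\int_{\R^3}\frac{I-\hat z\otimes\hat z}{|z|}\,g(v-z)\,dz .
\]
\end{thm}

The limit does not depend on $\chi$. Its law solves the linear Landau equation
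\[
\partial_tf+v\cdot\nabla_xf=\dv_v\big(A_\infty\,(\theta_*\nabla_vf+(1-\theta_*)vf)\big).
\]
In case (b) the Maxwellian $e^{-m|v|^2/2}$ is invariant. In case (c) the limit is deterministic. Integration by parts and Newton's shell theorem turn it into Chandrasekhar's law
\[
\dot V=-\frac{V}{4\pi|V|^3}\int_{|w|\le|V|}g(w)\,dw .
\]

For a fixed Debye length the dielectric function remains visible. Let $g_1$ be the standard Gaussian density on $\R$, and set
\[
\kappa=\kappa_k=\frac{\hat\Phi(k)}{\lambda^2},\qquad W(c)=\int_0^\infty se^{-s^2/2+ics}\,ds,\qquad
\nu_k(c)=\frac{g_1(c)}{|1+\kappa_kW(c)|^2}.
\]
The Lenard--Balescu matrix is
\begin{equation}\label{LBmatrix}
A_\lambda(v)=\frac1{8\pi^2}\int_{\R^3}\hat k\otimes\hat k\;\chi(|k|)^2\,\nu_k(\hat k\cdot v)\,\frac{dk}{|k|^3}.
\end{equation}

\begin{thm}\label{T2}
Assume \eqref{regime} with $p\ge p_0$ and $\lambda$ fixed. Then \eqref{conv} holds with $A=A_\lambda/\ell$.
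\end{thm}

\begin{rem}
Condition \eqref{regime} excludes a test particle identical to the others, that is, $Z=m=1$. The conjecture for that case \cite{NVW,DSR} is not proved here, and neither is the removal of the cutoff $\chi$. We have not tried to optimize the exponents.
\end{rem}

\subsection{Outline}
There are three tasks:
\begin{itemize}
\item[(i)] compute the characteristics of the slow variable on the logarithmic clock;
\item[(ii)] prove tightness;
\item[(iii)] identify the limit points by a martingale problem.
\end{itemize}
After the heuristics in Section~\ref{Sheur}, we carry out (i) in Sections~\ref{Ssetup}--\ref{Sibp}, (ii) in Section~\ref{Stight} and (iii) in Section~\ref{Sconv}. Theorem~\ref{T2} is proved in Section~\ref{S3}. The appendix contains facts about the linearized plasma and the limiting diffusion.

Several tools are borrowed. Perturbed test functions go back to \cite{PSV}, and stopping the path before it meets itself to \cite{KP}. Linear stability was used to control mean field systems for polynomial times in \cite{CR}. The main step, Proposition~\ref{Pibp}, is an integration by parts in the initial data. It is in the spirit of \cite{Bis,HM}, where a perturbation is compensated by varying a driving noise.

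\smallskip\noindent\textbf{Notation.} We fix $t_0>0$, $R>|v_0|\vee|v_0|^{-1}$ and $\varphi\in C_c^\infty(\R^3)$. Constants $C$ may depend on these and on $p$ and $\chi$. The symbol $\Lb$ stands for $CL^a$, and $\Lp$ for $CL^{a-p}$, where $a$ is an absolute constant that may change from line to line. The number $p_0$ is chosen large compared with the finitely many exponents $a$ that occur. A quantity is \emph{negligible} if it is $O(T^{-q})$ for every $q$. We put
\[
T_0=t_0T,\qquad \Lambda=T^{1/1000},\qquad \tau=T^{1/10},\qquad
\sigma^2=\frac{N\ve^2}{m^2}=\frac{\theta}{T\ell},\qquad \gamma=\frac{N\ve^2}m=\frac{1-\theta}{T\ell}.
\]
Finally, $\psi$ is a smooth nonincreasing function with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$.

\section{Proof of Theorem~\ref{T1}}
Until Section~\ref{Sconv} we assume only \eqref{regime}.

\subsection{Heuristics}\label{Sheur}
This subsection is not part of the proof. To first order, the acceleration of the test particle is the sum of a random field $F$ of size $\sigma$ and the drag exerted by its own wake. Freeze the velocity at $v$. Then $F$ produces quadratic variation at rate $2\sigma^2A_\lambda(v)$, and the drag is $-\gamma A_\lambda(v)v$.

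In \eqref{LBmatrix}, wave numbers below $1/\lambda$ are suppressed because $\kappa$ is large. Each dyadic range between $1/\lambda$ and $1$ contributes about $(\log2)A_\infty$. So $A_\lambda$ plays the role of the truncated second moment in \cite{DKM}, and the factor $\ell$ in \eqref{clock} normalizes it.

The difficulty is sensitivity. Nearby paths in the field $F$ should separate at a rate of about $T^{-1/3}$. An error of polynomial size is then of order one long before time $T$, so we cannot compare the path with that of a simpler model. Nor is the field ahead of the particle independent of the past, since every plasma particle acts at all times. Instead we vary the initial positions in a way that changes the field ahead and leaves the past path almost fixed. The divergence of this variation is, up to a small error, the field ahead. The divergence theorem then gives the missing martingale property.

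\subsection{Linear Setup}\label{Ssetup}
Write $*$ for convolution on $[0,\infty)$. Let $r_k^0(t)=|k|^2te^{-|k|^2t^2/2}$, and let $r_k$ solve
\begin{equation}\label{volt}
r_k+\kappa\,r_k^0*r_k=r_k^0 .
\end{equation}
Then $f\mapsto f+\kappa r_k^0*f$ has the inverse $f\mapsto f-\kappa r_k*f$. Define
\[
\phi_k(t,u)=e^{-i|k|ut}-\kappa\int_0^tr_k(t-s)e^{-i|k|us}\,ds,\qquad S_k(t)=\int_\R e^{-i|k|ct}\nu_k(c)\,dc .
\]
The following classical facts are proved in the appendix.

\begin{lemma}\label{Llin}
\begin{itemize}
\item[(i)] We have $r_k=-S_k'$ and, for $s,t\ge0$,
\[
\int\phi_k(t,u)\overline{\phi_k(s,u)}\,g_1(u)\,du=S_k(t-s)+\kappa(1+\kappa)S_k(t)S_k(s).
\]
\item[(ii)] The function $\nu_k$ is even, and
\[
\int\nu_k\,dc=\frac1{1+\kappa},\qquad\int c^2\nu_k\,dc=1,\qquad\int\frac{\nu_k}{1+c^2}\,dc\le\frac C{(1+\kappa)^2}.
\]
\item[(iii)] On bounded sets, $\nu_k$ and each of its derivatives are $O((1+\kappa)^{-2})$. For $\kappa\le16$, the $\nu_k$ form a bounded set in the Schwartz space.
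\end{itemize}
\end{lemma}

We shall often use the bounds
\begin{equation}\label{elem}
\kappa|k|^2\le1,\qquad\frac{\chi(|k|)}{1+\kappa}\le\lambda^2|k|^2,\qquad
|r_k|\le|k|\int|c|\nu_k\,dc\le\frac{|k|}{\sqrt{1+\kappa}}.
\end{equation}
We split $\nu_k=\nu_k^{\rm s}+\nu_k^{\rm f}$ into a slow and a fast part, where $\nu_k^{\rm s}(c)=\psi(|c|/(4R))\nu_k(c)$. The slow part is uniformly smooth. The fast part contains the weakly damped plasma waves.

The random field is $F=\sum_{k\in\CK}F_k$, where
\[
F_k(t,x)=-i\sigma L^{-3/2}\,k\,\hat\Phi(k)\;n^{-1/2}\sum_{j=1}^ne^{ik\cdot(x-y_j)}\phi_k(t,\hat k\cdot w_j).
\]
The drag along a path $x$ is
\[
\CD(s)=\gamma\int_0^sM(t,x_s-x_{s-t})\,dt,\qquad M(t,z)=L^{-3}\sum_{k\in\CK}ik\,\hat\Phi(k)^2r_k(t)e^{ik\cdot z}.
\]
We also need a corrector $\Xi$ and the field ahead $F^\sharp$:
\begin{align*}
\Xi(t,x,v)&=\sum_{k\in\CK}\int_0^\infty\psi(|k|s/\Lambda)\,F_k(t+s,x+sv)\,ds,\\
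F^\sharp(t,x,v)&=-\sum_{k\in\CK}\int_1^2\psi'(s)\,F_k\big(t+\Lambda s/|k|,\,x+\Lambda sv/|k|\big)\,ds .
\end{align*}
Integration by parts in $s$ gives
\begin{equation}\label{corr}
(\partial_t+v\cdot\nabla_x)\Xi=F^\sharp-F .
\end{equation}

Say that a field $G(t,x)=\sum_k\int F_k(t+s,x)\mu_k(ds)$ has the \emph{symbol} $a(k,c)=\int e^{-i|k|cs}\mu_k(ds)$, and put $a_t=ae^{-i|k|ct}$. By Lemma~\ref{Llin}(i), two real fields of this kind satisfy
\begin{multline}\label{cov}
\E[G(t,x)\otimes G'(t',x')]=\sigma^2L^{-3}\sum_{k\in\CK}k\otimes k\;\hat\Phi(k)^2e^{ik\cdot(x-x')}\\
\times\Big[\int a_t\overline{a'_{t'}}\,\nu_k\,dc+\kappa(1+\kappa)\int a_t\nu_k\,dc\ \overline{\int a'_{t'}\nu_k\,dc}\Big].
\end{multline}
By the Cauchy--Schwarz inequality, the bracket is at most $\|a\|_k\|a'\|_k$ in modulus, where $\|a\|_k^2=(1+\kappa)\int|a|^2\nu_k\,dc$.

Let $c'=c-\hat k\cdot v$ and $b(z)=-\int\psi'(s)e^{-isz}ds$. The symbols of $F$, $F^\sharp$ and $\Xi$ are
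\[
1,\qquad b(\Lambda c')\qquad\text{and}\qquad a^\Xi=\frac{1-b(\Lambda c')}{i|k|c'} .
\]
For $|v|\le2R$ we have $|\nabla_v^ja^\Xi|\le C\Lambda^{1+j}/(|k|(1+|c|))$. Hence Lemma~\ref{Llin}(ii), \eqref{elem} and $\lambda\le\Lambda$ give
\begin{equation}\label{symb}
\chi(|k|)\,\|\nabla_v^ja^\Xi\|_k\le C\Lambda^{2+j},\qquad 0\le j\le3 .
\end{equation}

\begin{lemma}\label{Lahead}
Uniformly in $k$, $s\ge0$ and $|v|\le2R$, the integral $\int b(\Lambda c')e^{-i|k|cs}\nu_k\,dc$ and its $v$-gradient are negligible. Consequently, for $0\le s\le t$, the covariance $\E[F^\sharp(t,x,v)\otimes F(s,x')]$ and its gradient in $(x,x',v)$ are negligible.
\end{lemma}
\begin{proof}
On the support of $\nu_k^{\rm f}$ we have $|c'|\ge1$, and $b$ is a Schwartz function. The contribution of $\nu_k^{\rm s}$ is an average of values of its Fourier transform at points $\ge\Lambda$, multiplied by phases. It is negligible by Lemma~\ref{Llin}(iii). A $v$-derivative costs a factor $\Lambda$. For the second claim, apply the first one to both terms in \eqref{cov}.
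\end{proof}

\begin{rem}\label{Rsum}
In \eqref{cov}, in $M$ and $\nabla_zM$, and in the Riemann sums for $A_\lambda$ and $\nabla A_\lambda$, we may replace $L^{-3}\sum_k$ by $(2\pi)^{-3}\int dk$. For times and distances of order at most $T$, the error is $O(T^{-2})$, apart from the factor $\sigma^2$.

Indeed, all summands that we use are $O(\Lambda^{10}|k|^{-2})$, which disposes of $|k|\le T^{-3}$. For $|k|\ge T^{-3}$, they involve only $S_k$ and $r_k$ on $[0,T^4]$, or $\nu_k$ on a bounded set. Differentiating \eqref{volt} in $k$, and using the explicit inverse and $|r_k|\le1$, we see that their $k$-gradients are $O(T^a)$ with $a$ absolute. The mesh is $2\pi T^{-p}$.
\end{rem}

After this replacement we can use the bound
\begin{equation}\label{sphere}
\Big|\int_{S^2}e^{i\hat k\cdot z}f(\hat k)\,d\hat k\Big|\le\frac{C\|f\|_{C^1}}{1+|z|},
\end{equation}
which follows from one integration by parts in the polar angle. We also use the approximate identity
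\[
J_a(c)=\frac1\pi\int_0^\infty\psi(s/a)\cos(sc)\,ds=aJ_1(ac).
\]
Here $J_1$ is a Schwartz function of integral one, and its higher moments vanish.

\subsection{Moment Estimates}
Call a real random variable a \emph{linear statistic} if it has the form
\begin{equation}\label{stat}
G=n^{-1/2}\sum_j\mathsf g(y_j,w_j),\qquad\mathsf g(y,w)=\sum_{k\in\CK}\int_{[0,L^2]}e^{-ik\cdot(y+sw)}\mu_k(ds),
\end{equation}
with complex measures $\mu_k$ of total variation at most $\Lb$. The components of $F/\sigma$, $F^\sharp/\sigma$, $\Xi/\sigma$ and of their $(x,v)$-derivatives are linear statistics.

Let $\CS_1$ be the supremum of
\[
\sqrt n\,\Big|\frac1n\sum_je^{ik'\cdot(y_j+sw_j)-ik\cdot(y_j+tw_j)}-\1_{\{k=k'\}}e^{-|k|^2(t-s)^2/2}\Big|
\]
over $k,k'\in\CK\cup\{0\}$ and $s,t\in[0,L^2]$. Let $\CS_2$ be the supremum of the moduli of $F$, $F^\sharp$, $\Xi$ and of their $(x,v)$-derivatives up to order two, over $t\le2T_0$, $|x|\le4RT_0$ and $|v|\le2R$. Put
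\[
\CS=\max\{\CS_1/L,\ \CS_2/(\sigma\Lambda^6)\}.
\]

\begin{lemma}\label{Lgood}
The probability $\P[\CS\ge1]$ is negligible.
\end{lemma}
\begin{proof}
Let $q\ge8$. For a sum $G=n^{-1/2}\sum_j\mathsf g(y_j,w_j)$ with centred terms, Rosenthal's inequality gives $\|G\|_q\le C_q(\|G\|_2+n^{-1/4}\|\mathsf g\|_q)$. So the centred sums in $\CS_1$ and their first derivatives in $(s,t)$ are bounded in $L^q$. Sobolev's inequality on unit squares yields $\E[\CS_1^q]\le C_qL^{10}$.

Next consider a field in $\CS_2$, or one of its first derivatives in $(t,x,v)$. Its standard deviation is at most $C\sigma\Lambda^5$ by \eqref{cov}, \eqref{symb} and $L^{-3}\sum|k|^{-2}\le C$. Here a time derivative multiplies the symbol by $-i|k|c$, and we use $\|\,|k|c\,\|_k^2\le2$ and the pointwise bound on $a^\Xi$. The same two inequalities give $\E[\CS_2^q]\le C_qT^4(\sigma\Lambda^5)^q$. Now apply Markov's inequality with $q$ large.
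\end{proof}

The diffusion will come from the quadratic field
\[
Q(t,x,v)=F(t,x)\cdot\nabla_v\big(\nabla\varphi(v)\cdot\Xi(t,x,v)\big).
\]
On $\{\CS\le2\}$ we have $|Q|+|\nabla_{x,v}Q|\le C\sigma^2\Lambda^{12}$.

\begin{lemma}\label{LLLN}
With probability at least $1-C/T$,
\[
\Big|\frac1\tau\int_0^\tau Q(t+s,x+sv,v)\,ds-\sigma^2\dv(A_\lambda\nabla\varphi)(v)\Big|\le C\sigma^2T^{-1/50}
\]
simultaneously for all $t\in\tau\mathbb Z\cap[0,T_0]$, $|x|\le2RT_0$ and $(2R)^{-1}\le|v|\le2R$.
\end{lemma}
\begin{proof}
\textbf{The mean.} We have $\E Q=\dv_v(\E[F\otimes\Xi]\nabla\varphi)$, and $\E[F\otimes\Xi]$ does not depend on $x$. By the symmetry $k\mapsto-k$, only the real part of the bracket in \eqref{cov} contributes.

For its first term, note that $\operatorname{Re}a^\Xi=\pi|k|^{-1}J_\Lambda(c')$. Splitting $\nu_k$ into its slow and fast parts shows that $\int J_\Lambda(c')\nu_k\,dc-\nu_k(\hat k\cdot v)$ is negligible, together with its $v$-gradient. By Remark~\ref{Rsum}, this term contributes $\sigma^2(A_\lambda+O(T^{-2}))$ in $C^1$.

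For the second term put $\alpha(t)=\int a^\Xi e^{-i|k|c't}\nu_k\,dc$. By Lemma~\ref{Lahead}, $\alpha'(t)$ equals $-\int e^{-i|k|c't}\nu_k\,dc$ up to a negligible error. So the real part of the second term is $-\frac12\kappa(1+\kappa)\partial_t|\alpha|^2$, up to an error that is negligible in $C^1$. Since $|\alpha(t)|=|\int a^\Xi_t\nu_k\,dc|$, \eqref{symb} bounds its contribution to the time average by $C\sigma^2\Lambda^5/\tau$.

\textbf{The fluctuation.} Consider two of the fields $F$, $\Xi$, $\nabla_v\Xi$ at the points $(t+s,x+sv,v)$ and $(t+s',x+s'v,v)$. In \eqref{cov}, a derivative of the bracket in $\hat k$ costs at most a factor $C\Lambda$. By Remark~\ref{Rsum}, \eqref{symb} and \eqref{sphere}, their covariance is at most
\[
C\sigma^2\Lambda^7\int_0^1\frac{d\rho}{1+\rho|s-s'|}+C\sigma^2T^{-2}\le\frac{C\sigma^2\Lambda^7}{(1+|s-s'|)^{1/2}} .
\]
Let $\bar Q$ be the centred time average, divided by $\sigma^2$. Suppose first that the fields were jointly Gaussian. Wick's formula would give $\E[\bar Q^2]\le C\Lambda^{14}\tau^{-1}\log\tau\le CT^{-2/25}$. All moments of a Gaussian quadratic form are comparable, so $\E[\bar Q^{1000}]\le CT^{-40}$.

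A mixed moment of at most $2000$ linear statistics differs from its Gaussian value by at most $\Lb n^{-1/2}$, as one sees by expanding the product. So the last bound holds for the true fields, and $\P[|\bar Q|>T^{-1/50}]\le CT^{-20}$. Take a union bound over $t$ and over a net of mesh $1/T$ in $(x,v)$, at most $CT^{10}$ points in all. The bound on $\nabla_{x,v}Q$ extends the estimate to all $(x,v)$.
\end{proof}

\subsection{The Response of the Plasma}
For an arbitrary continuous path $x$, solve the first equation of \eqref{newton} with this path, and put
\[
\CF(s)=-\frac\ve m\sum_j\nabla\Phi(x_s-Y_j(s)),\qquad\CE(s)=\CF(s)-F(s,x_s)-\CD(s).
\]
These are functions of the initial data and of $x|_{[0,s]}$. The true path is the solution of $\ddot x_s=\CF(s)$. We regard the path and $y=(y_1,\dots,y_n)$ as separate variables, and we measure variations $(\xi,z)$ of $(x,y)$ in the norm
\begin{equation}\label{norm}
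\sup_s|\xi_s|+\sqrt n\max_j|z_j| .
\end{equation}

\begin{lemma}\label{Lrem}
On $\{\CS\le2\}$, for every path $x$ and every $s\le T_0$, the remainder $\CE(s)$ and its first and second derivatives with respect to the norm \eqref{norm} are at most $\Lb\delta$.
\end{lemma}
\begin{proof}
Since $\Phi$ is a trigonometric polynomial, all quantities are analytic in $(x,y)$ as long as the solution exists. By Cauchy's estimates it suffices to bound $\CE$ after a complex variation of norm at most one. Such a variation changes the empirical averages in $\CS_1$ by $O(n^{-1/2})$.

Let $Y_j^0(t)=y_j+tw_j$ and $\varrho_k=n^{-1}\sum_je^{-ik\cdot Y_j}$, and define $\varrho_k^0$ in the same way from $Y^0$. Then
\[
\ddot Y_j=-\sum_{k\in\CK}ik\,U_ke^{ik\cdot Y_j},\qquad U_k=\kappa_k\varrho_k+\ve L^{-3}\hat\Phi(k)e^{-ik\cdot x}.
\]
Put $U(t)=\sup_{s\le t}\max_k|U_k(s)|$, so that $U(0)\le\Lb\delta$. As long as $U\le\delta^{2/3}$, a continuity argument gives $|Y_j-Y_j^0|\le\Lb U\le1$. Taylor expansion yields
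\[
\varrho_k(t)=\varrho_k^0(t)-\sum_{k'\in\CK}k\cdot k'\int_0^t(t-s)U_{k'}(s)\,\frac1n\sum_je^{ik'\cdot Y_j^0(s)-ik\cdot Y_j^0(t)}\,ds+O(\Lb U^2).
\]
By the bound on $\CS_1$, this says that $\varrho_k+r_k^0*U_k=\varrho_k^0+O(\Lb(U^2+\delta U))$. We invert, using $|r_k|\le1$ and $\kappa\le L^2$:
\begin{equation}\label{dens}
\varrho_k=\varrho_k^0-\kappa r_k*\varrho_k^0-\ve L^{-3}\hat\Phi(k)\,r_k*e^{-ik\cdot x}+O\big(\Lb(U^2+\delta U)\big).
\end{equation}
As $|\varrho_k^0|\le\Lb\delta$, we get $U\le\Lb\delta<\delta^{2/3}/2$. So this bound holds up to time $T_0$.

Now insert \eqref{dens} in $\CF=-(\ve N/m)\sum_kik\hat\Phi(k)\varrho_ke^{ik\cdot x}$. The explicit terms give $F+\CD$. The error is at most $(\ve N/m)\Lb\delta^2=(\gamma+\sigma)\Lb\delta$.
\end{proof}

Let $\bar v_{s',s}$ be the mean of $v$ over $[s',s]$, with $\bar v_{s,s}=v_s$, and define
\[
\beta_t=\beta_t(v)=\sup_{0\le s'\le s\le t}\big(|\bar v_{s',s}|\vee|\bar v_{s',s}|^{-1}\big).
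\]
The function $\beta_t\wedge2R$ is continuous and nondecreasing in $t$. It is Lipschitz in $v$ for the supremum norm. If $\beta_t\le2R$, then $|x_s-x_{s'}|\ge|s-s'|/(2R)$ for $s,s'\le t$.

\begin{lemma}\label{Ldrag}
For $t\le T_0$ and $|z|\le2RT_0$,
\begin{equation}\label{Mbound}
|M(t,z)|+|\nabla_zM(t,z)|\le\frac{C\lambda}{1+|z|}.
\end{equation}
If $s\le T_0$, $\CS\le2$ and $\beta_s\le2R$, then the true path satisfies $|\CD(s)|\le CT^{-0.99}$ and $|\dot v_s|\le CT^{-0.49}$. If also $s\ge2\tau$, then
\[
|\CD(s)+\gamma A_\lambda(v_s)v_s|\le CT^{-1-1/20}.
\]
\end{lemma}
\begin{proof}
Write $\rho=|k|$. By Remark~\ref{Rsum} and Lemma~\ref{Llin}(i), up to an error $O(T^{-2})$,
\[
M(t,z)=-\frac1{(2\pi)^3}\int_0^1\chi(\rho)^2\,d\rho\int_\R c\,\nu_k(c)\,dc\int_{S^2}\hat k\,e^{i\rho(\hat k\cdot z-ct)}\,d\hat k .
\]
Now \eqref{elem} and \eqref{sphere} give \eqref{Mbound}. The bound on $\CD$ follows, and the bound on $\dot v$ follows from Lemma~\ref{Lrem}. For the last claim we split the integral that defines $\CD(s)/\gamma$ with the weights $\psi(t/\tau)$ and $1-\psi(t/\tau)$.

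\textbf{Recent past.} Replacing $x_s-x_{s-t}$ by $tv_s$ costs at most $C\lambda\tau^3T^{-0.49}$. By the symmetry $(\hat k,c)\mapsto(-\hat k,-c)$, the time integral then becomes $\pi\rho^{-1}J_{\tau\rho}(c-\hat k\cdot v_s)$. For $|u|\le2R$ and $a>0$, Lemma~\ref{Llin}(iii) and \eqref{elem} give
\[
\Big|\int J_a(c-u)\,c\,\nu_k(c)\,dc-u\,\nu_k(u)\Big|\le\frac{C(1\wedge a^{-1})}{\sqrt{1+\kappa}} .
\]
For $a\le1$ this follows by bounding both terms, and for $a\ge1$ by splitting $\nu_k$ into its slow and fast parts. Hence the straightened part equals $-A_\lambda(v_s)v_s+O(\lambda\tau^{-1}\log\tau)$.

\textbf{Remote past, slow part.} Two integrations by parts in $c$ give
\[
\chi(\rho)^2\Big|\int c\,e^{-i\rho ct}\nu_k^{\rm s}\,dc\Big|\le\frac{C\chi(\rho)^2}{(1+\kappa)^2\rho^2t^2}\le\frac{C\lambda^2}{t^2}.
\]
The integral over $t\ge\tau$ is at most $C\lambda^2/\tau$.

\textbf{Remote past, fast part.} The phase $\rho(\hat k\cdot(x_s-x_{s-t})-ct)$ has $t$-derivative $\rho(\hat k\cdot v_{s-t}-c)$, of modulus at least $\rho|c|/2$. We integrate by parts once in $t$. The new amplitude
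\[
\frac{(1-\psi(t/\tau))\,c\,\hat k}{\rho\,(c-\hat k\cdot v_{s-t})}
\]
has $C^1(S^2)$ norm at most $C/\rho$. Its $t$-derivative has norm at most $C\rho^{-1}(\tau^{-1}\1_{\{t\le2\tau\}}+T^{-0.49})$. Since $|x_s-x_{s-t}|\ge t/(2R)$, \eqref{sphere} gains a factor $C/(\rho t)$, also in the boundary term at $t=s$. Finally, $\int_0^1\chi^2\rho^{-2}(1+\kappa)^{-1}d\rho\le\lambda^2$. So this part is at most $C\lambda^2(\tau^{-1}+T^{-0.49}\log T)$.

All errors are $O(T^{-1/20})$, and $\gamma\le1/T$.
\end{proof}

\subsection{The Characteristics}\label{Sibp}
The next proposition says that the field ahead is centred given the past of the true path.

\begin{proposition}\label{Pibp}
Let $t\le T_0$. Let $H$ be a function of $(v_s)_{s\le t}$ that vanishes when $\beta_t\ge2R$. Assume that $|H|$ and the Lipschitz constant of $H$ for the supremum norm are at most $C$. Then
\[
\big|\E\big[\psi(\CS)\,H\,F^\sharp(t,x_t,v_t)\big]\big|\le CT^{-3/2}.
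\]
\end{proposition}
\begin{proof}
If $\sigma<T^{-2}$, the claim follows from the definition of $\CS$. So let $\sigma\ge T^{-2}$. We fix the velocities $w_j$ and construct a vector field on $\TT^n$. All estimates are made on $\{\CS\le2,\ \beta_t\le2R\}$.

\textbf{Step 1: vector fields.} To a linear statistic $G$ as in \eqref{stat} we associate
\[
\partial_G=-n^{-1/2}\sum_j(\nabla_y\Delta_y^{-1}\mathsf g)(y_j,w_j)\cdot\nabla_{y_j}.
\]
This field has norm at most $\Lb$ in the sense of \eqref{norm}. If $G'$ is another linear statistic, then
\begin{equation}\label{stein}
\dv\partial_G=-G,\qquad\partial_GG'=\E[GG']+O(\Lb n^{-1/2}).
\end{equation}
Indeed, $\partial_GG'$ is a superposition of the empirical averages in $\CS_1$, and its mean is $\E[GG']$ by integration by parts on $\TT$. The error term obeys the same bound after a differentiation in $y$ in the norm \eqref{norm}. It also does so after a differentiation in the parameters $x,v$ of our statistics, since the derivatives are again linear statistics. Whenever we insert values of the path for these parameters, $\E[GG']$ and $\dv\partial_G$ are computed with the parameters frozen.

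\textbf{Step 2: localized impulses.} For $u\in[0,t]$ let
\[
\xi_u(s)=(s-u)_+\,\psi((s-u)/\tau).
\]
The derivative of $\xi_u$ jumps by one at $u$. Away from $u$, its second derivative is a smooth function $\eta_u$ supported in $[u+\tau,u+2\tau]$, with $\|\eta_u\|_1\le C$ and $\|\eta_u'\|_1\le C/\tau$. Let $\partial_{u,i}$ denote the derivative with respect to the path $(x,v)$ in the direction $(\xi_u,\xi_u')e_i$, at fixed $y$.

We now make the plasma supply the force $\eta_ue_i$. Choose $k_0\in[1/4,1/2]\cap(2\pi/L)\mathbb Z$. In this step, $\kappa$, $\nu$, $S$ and $\hat\Phi$ are taken at $|k|=k_0$. Let $F^{(i)}=e_i\cdot(F_{k_0e_i}+F_{-k_0e_i})$, and define
\begin{align*}
G_{u,i}&=\frac1{d_i(v_u)}\int\eta_u(s')\,F^{(i)}\big(s',x_u+(s'-u)v_u\big)\,ds',\\
d_i(v)&=2\sigma^2L^{-3}k_0^2\hat\Phi^2\int_\R S(s')\cos(k_0v^is')\,ds' .
\end{align*}
The last integral equals $2\pi\nu(v^i)/k_0$ and is bounded below for $|v|\le2R$. Hence $G_{u,i}$ is a linear statistic. By \eqref{cov}, its covariance with $F(s,x_s)$ is
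\[
e_i\,\frac{\int\eta_u(s')\big[S(s-s')+\kappa(1+\kappa)S(s)S(s')\big]\cos\big(k_0(x_s-x_u-(s'-u)v_u)^i\big)\,ds'}{\int S(s')\cos(k_0v_u^is')\,ds'} .
\]
Here $\kappa\le16$, so $S$ decays rapidly. The term with $S(s)S(s')$ is negligible because $s'\ge\tau$. By Lemma~\ref{Ldrag}, the argument of the cosine is $k_0v_u^i(s-s')+O(T^{-0.49}(s-u)^2)$. Moreover, $\|\eta_u(\cdot-a)-\eta_u\|_1\le C|a|/\tau$. So the covariance differs from $\eta_u(s)e_i$ by at most $C(\tau^{-1}+\tau^2T^{-0.49})$ in $L^1([0,t],ds)$.

Define a matrix kernel on $[0,t]^2$ by
\[
K(s,u)e_i=\partial_{u,i}\CF(s)+\partial_{G_{u,i}}\CF(s)-\eta_u(s)e_i .
\]
Recall that $\CF=F+\CD+\CE$ and that $\CD$ does not depend on $y$. By the preceding estimate, \eqref{stein} and Lemma~\ref{Lrem}, the last two terms together are $o(1)$ in $L^1(ds)$. The first term equals
\[
\partial_iF(s,x_s)\xi_u(s)+\gamma\int_0^s\partial_{z_i}M(s-s',x_s-x_{s'})\big(\xi_u(s)-\xi_u(s')\big)\,ds'+O(\Lb\delta).
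\]
By \eqref{Mbound}, its $L^1$ norm is at most $C\tau^2T^{-0.49}$. Therefore, for large $T$,
\begin{equation}\label{contr}
\sup_u\int_0^t|K(s,u)|\,ds\le\frac12 .
\end{equation}
The kernel $K$ and its derivatives along any $\partial_{u,i}$ or $\partial_{G_{u,i}}$ are bounded by $\Lb$. Thus $I-K$ has an inverse of norm at most $2$ on $L^1$, and at most $\Lb$ on $C([0,t])$.

\textbf{Step 3: the variation.} Let $G$ be a component of $F^\sharp(t,x_t,v_t)$, and put
\[
f(s)=\partial_G\CF(s),\qquad h=(I-K)^{-1}f,\qquad\CV=\partial_G+\sum_i\int_0^th^i(u)\,\partial_{G_{u,i}}\,du .
\]
These are smooth functions of the path and of $y$ near the true values. Let $\partial$ be one of the derivatives $\partial_{u,i}$ or $\partial_{G_{u,i}}$. By \eqref{stein} and Lemmas~\ref{Lahead} and~\ref{Lrem}, we have $|f|+|\partial f|\le\Lp$ on $[0,t]$. Since $\partial h=(I-K)^{-1}(\partial f+(\partial K)h)$, it follows that
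\begin{equation}\label{hsmall}
\sup_{s\le t}\big(|h(s)|+|\partial h(s)|\big)\le\Lp .
\end{equation}

\textbf{Step 4: the divergence.} We now substitute the true path $x=x(y)$ in $\CV$. Its derivatives in $y$ may be exponentially large, but they cancel from the divergence, as follows.

Let $B$ be the operator with kernel $B(s,u)e_i=\eta_u(s)e_i-\partial_{u,i}\CF(s)$. This kernel vanishes for $u\ge s$, so $I+B$ is invertible. For each of the $3n$ coordinates $y_\alpha$ of $y$, put
\[
q_\alpha=(I+B)^{-1}\frac{\partial\CF}{\partial y_\alpha}.
\]
The function $q_\alpha$ is continuous, and $q_\alpha(s)$ depends on the path only through $x|_{[0,s]}$. Differentiating the equation $\ddot x=\CF$ gives
\begin{equation}\label{xder}
\frac{\partial x_s}{\partial y_\alpha}=\int_0^t\xi_u(s)\,q_\alpha(u)\,du .
\end{equation}
The equation $h=f+Kh$ says that $(I+B)h=\sum_\alpha\CV^\alpha\,\partial\CF/\partial y_\alpha$. Hence
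\begin{equation}\label{ident}
\sum_\alpha\CV^\alpha q_\alpha(s)=h(s),
\end{equation}
and this holds for all paths near the true one.

Apply $\partial_{u,i}$ to \eqref{ident} with $s<u$. Then $\partial_{u,i}q_\alpha(s)=0$. Letting $s\uparrow u$, we obtain
\[
\sum_\alpha(\partial_{u,i}\CV^\alpha)\,q^i_\alpha(u)=\lim_{s\uparrow u}\partial_{u,i}h^i(s).
\]
By \eqref{xder} and the chain rule, the left side, summed over $i$ and integrated over $u$, is the part of the divergence that comes from the dependence of $\CV$ on the path. The other part is given by \eqref{stein}. So the divergence of $y\mapsto\CV(x(y),y)$ equals
\[
-G+\sum_i\int_0^t\Big[\lim_{s\uparrow u}\partial_{u,i}h^i(s)+\partial_{G_{u,i}}h^i(u)-h^i(u)G_{u,i}\Big]du=-G+O(\Lp),
\]
where we used \eqref{hsmall}.

\textbf{Step 5: conclusion.} By \eqref{xder} and \eqref{ident}, the derivative of the true velocity $v_s$ along $\CV$ is $\int\xi_u'(s)h(u)\,du$. Thus $|\CV H|\le\Lp$ almost everywhere. Furthermore, $|\CV\psi(\CS)|\le\Lb\1_{\{\CS\ge1\}}$, which has negligible expectation.

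The field $\psi(\CS)H\CV$, extended by zero, is Lipschitz on $\TT^n$. So its divergence has integral zero. Averaging over the $w_j$ gives $|\E[\psi(\CS)HG]|\le\Lp$.
\end{proof}

Call $(H_t)_{t\le T_0}$ an \emph{admissible weight} if each $H_t$ is as in Proposition~\ref{Pibp}, with a common constant, and $t\mapsto H_t$ has total variation at most $C$. Let $\CL_T$ be the operator \eqref{gen} with $\theta$ and $A_\lambda/\ell$ in place of $\theta_*$ and $A$. Lemma~\ref{Llin}(iii) and \eqref{elem} show that $A_\lambda/\ell$ is bounded in $C^1$ on compact sets, uniformly in $\lambda$.

\begin{proposition}\label{Pchar}
For every admissible weight,
\[
\Big|\E\int_0^{T_0}H_t\,\big(d\varphi(v_t)-T^{-1}\CL_T\varphi(v_t)\,dt\big)\Big|\le CT^{-1/50}.
\]
\end{proposition}
\begin{proof}
Integration by parts in $t$ shows that the integral is bounded. By Lemma~\ref{Lgood} we may therefore insert the factor $\psi(\CS)$. Put $\varphi_1=\nabla\varphi\cdot\Xi$. On $\{\CS\le2,\ \beta_t\le2R\}$, \eqref{corr} and Lemmas~\ref{Lrem} and~\ref{Ldrag} give
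\[
\frac d{dt}\big(\varphi(v_t)+\varphi_1(t,x_t,v_t)\big)=\nabla\varphi\cdot F^\sharp+\nabla\varphi\cdot\CD+Q+O(T^{-1.4}).
\]
We multiply by $H_t$, integrate, and consider the terms in turn.

The term with $\varphi_1$ is $O(\sigma\Lambda^6)$, because $H$ has bounded variation. The term with $F^\sharp$ has expectation $O(T^{-1/2})$ by Proposition~\ref{Pibp}. By Lemma~\ref{Ldrag}, we may replace $\CD(t)$ by $-\gamma A_\lambda(v_t)v_t$ at a cost $O(T^{-1/20})$.

For the term with $Q$, cut $[0,T_0]$ into blocks of length $\tau$. The last block, and the block in which $\beta$ reaches $2R$, contribute $O(\tau\sigma^2\Lambda^{12})$. Freezing $H$ on all earlier blocks has a total cost of the same order. On such a block, $(x,v)$ stays within $C\tau^2T^{-0.49}$ of free motion. By Lemma~\ref{LLLN} we may thus replace $Q$ by $\sigma^2\dv(A_\lambda\nabla\varphi)(v_t)$ at a total cost $O(T^{-1/50})$. The exceptional event of that lemma contributes $O(\Lambda^{12}/T)$.

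The claim follows from $\sigma^2=\theta/(T\ell)$ and $\gamma=(1-\theta)/(T\ell)$.
\end{proof}

\subsection{Tightness Arguments}\label{Stight}
Let $\Upsilon$ be uniform on $(0,1)$ and independent of the plasma. Define
\[
\zeta_T=t_0\wedge\inf\{t:\psi(\beta_{Tt}/R)\le\Upsilon\},\qquad V^T_t=v_{T(t\wedge\zeta_T)} .
\]
Then $|V^T|\le2R$. Given the plasma, the event $\{\zeta_T>t\}$ has probability $\psi(\beta_{Tt}/R)$ for $t<t_0$. So a factor $\psi(\beta_t/R)$ in the weight of Proposition~\ref{Pchar} amounts to stopping at $\zeta_T$.

\begin{lemma}\label{Ltight}
The processes $V^T$ are tight in $C([0,t_0],\R^3)$.
\end{lemma}
\begin{proof}
Fix $s$ and $a>0$ with $s+a\le t_0$. For $s\le t\le s+a$ let $D_t=|V_t^T-V_s^T|^2$ and $D_t^*=\sup_{s\le u\le t}D_u$. On bounded sets, $|v-v'|^2$ and $|v-v'|^4$ are finite sums of products of a function in $C_c^\infty$ of $v$ and a Lipschitz function of $v'$. So Proposition~\ref{Pchar} applies to them with $v'=v_{Ts}$.

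For $|v|,|v'|\le2R$ we have $|\CL_T|v-v'|^2|\le C$ and $|\CL_T|v-v'|^4|\le C|v-v'|^2$. Hence, uniformly in $t$,
\[
\E[D_t]\le Ca+o(1),\qquad\E[D_t^2]\le Ca^2+o(1).
\]
The running maximum is monotone in time and Lipschitz in the path, so it may be included in the weight. This gives $|\E\int_s^tD_u^*\,dD_u|\le Ca\,\E[D_t^*]+o(1)$.

Pathwise, $\int_s^tD_u^*\,dD_u=D_t^*D_t-\frac12(D_t^*)^2$, and hence $(D_t^*)^2\le4D_t^2-4\int_s^tD_u^*\,dD_u$. Together with the Cauchy--Schwarz inequality, these bounds yield
\[
\limsup_{T\to\infty}\E\Big[\sup_{s\le t\le s+a}|V_t^T-V_s^T|^4\Big]\le Ca^2 .
\]
Summing over a partition of $[0,t_0]$ and letting $a\to0$ verifies the modulus of continuity criterion \cite[Theorem~7.3]{Bil}.
\end{proof}

\subsection{Proof of Convergence}\label{Sconv}
Call a matrix field $A$ \emph{regular} if it is smooth, bounded, symmetric and positive definite, and if $A(Ov)=OA(v)O^{-1}$ for all orthogonal matrices $O$.

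\begin{lemma}\label{Lconv}
If $A_\lambda/\ell\to A$ in $C^1$ on compact sets and $A$ is regular, then \eqref{conv} holds.
\end{lemma}
\begin{proof}
Let $(\tilde V,\zeta)$ be a limit point of $(V^T,\zeta_T)$. Take $s_1\le\dots\le s_l\le s<t\le t_0$ and a bounded Lipschitz function $\Psi$. Apply Proposition~\ref{Pchar} with
\[
H_u=\1_{[Ts,Tt]}(u)\,\Psi(v_{Ts_1},\dots,v_{Ts_l})\,\psi(\beta_u/R).
\]
In the limit we get
\[
\E\Big[\Psi(\tilde V_{s_1},\dots,\tilde V_{s_l})\Big(\varphi(\tilde V_t)-\varphi(\tilde V_s)-\int_{s\wedge\zeta}^{t\wedge\zeta}\CL\varphi(\tilde V_u)\,du\Big)\Big]=0 .
\]
The increment vanishes on $\{\zeta\le s\}$. So it is a martingale increment also for the filtration generated by $(\tilde V_t,t\wedge\zeta)$. Continue $\tilde V$ after time $\zeta$ by a conditionally independent diffusion with generator $\CL$. The resulting process solves the martingale problem for $\CL$. By Lemma~\ref{Ldiff} it has the law of $V$.

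If $\zeta_T<t_0$, then $\beta_{\zeta_T}(V^T)\ge R$. This is a closed condition on $(V^T,\zeta_T)$. Therefore
\[
\limsup_{T\to\infty}\P[\zeta_T<t_0]\le\P[\beta_{t_0}(V)\ge R],
\]
and the same bound holds for $\P[\zeta<t_0]$. By Lemma~\ref{Ldiff} it tends to zero as $R\to\infty$. Hence $(v_{Tt})_{t\le t_0}$ converges weakly to $(V_t)_{t\le t_0}$. The positions converge by integration, and $t_0$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
It remains to count the dyadic ranges in \eqref{LBmatrix}. All estimates below hold in $C^1$ on compact sets.

By Lemma~\ref{Llin}(iii) and \eqref{elem}, the wave numbers $|k|\le1/\lambda$ contribute at most $C\int_0^{1/\lambda}\lambda^2\rho\,d\rho\le C$. For $|k|\ge1/\lambda$ we have $\kappa\le(\lambda|k|)^{-2}\le1$ and $\nu_k=g_1+O(\kappa)$. This error also contributes $O(1)$. Hence
\[
A_\lambda(v)=\frac{\log\lambda}{8\pi^2}\int_{S^2}\hat k\otimes\hat k\;g_1(\hat k\cdot v)\,d\hat k+O(1).
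\]
With the Dirac mass $\delta_0$, we have
\[
g_1(\hat k\cdot v)=\int\delta_0(\hat k\cdot z)g(v-z)\,dz,\qquad
\int_{S^2}\hat k\otimes\hat k\;\delta_0(\hat k\cdot z)\,d\hat k=\pi\,\frac{I-\hat z\otimes\hat z}{|z|}.
\]
Thus $A_\lambda=\ell A_\infty+O(1)$. The spherical integral shows that $A_\infty$ is regular, so Lemma~\ref{Lconv} applies.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S3}
By Lemma~\ref{Lconv} we only need to show that $A_\lambda$ is regular for fixed $\lambda$. Symmetry and equivariance are clear from \eqref{LBmatrix}. The matrix is positive definite because $\nu_k>0$. Lemma~\ref{Llin}(iii) and \eqref{elem} allow differentiation under the integral to any order, so $A_\lambda$ is smooth.

Finally, Lemma~\ref{Llin}(ii) gives
\[
\int_{S^2}\nu_k(\hat k\cdot v)\,d\hat k=\frac{2\pi}{|v|}\int_{-|v|}^{|v|}\nu_k(c)\,dc\le\frac{2\pi}{|v|(1+\kappa)} .
\]
By \eqref{elem}, it follows that $|A_\lambda(v)|\le C\lambda^2/|v|$. So $A_\lambda$ is bounded. \qed

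\section*{Appendix A}
\setcounter{lemma}{0}
\renewcommand{\thelemma}{A.\arabic{lemma}}

\begin{proof}[Proof of Lemma~\ref{Llin}]
For real $c$ we have $W(-c)=\overline{W(c)}$ and $\operatorname{Im}W(c)=\pi cg_1(c)$. Also $W(0)=1$. So $W$ does not take values in $(-\infty,0]$ on $\R$, and $|1+\kappa W|\ge(1+\kappa)/C$ on bounded sets. Moreover, $W$ vanishes at infinity and has bounded derivatives. This proves (iii) and shows that $\nu_k$ is even.

Write $\langle f\rangle=\int fg_1\,du$. On $L^2(g_1)$ let $Pf=f+\kappa\langle f\rangle$, and consider the equivalent scalar product
\[
[f,f']=\langle(P^{-1}f)\overline{f'}\rangle=\langle f\overline{f'}\rangle-\frac\kappa{1+\kappa}\langle f\rangle\overline{\langle f'\rangle}.
\]
The operator $\mathsf Hf=P(uf)$ is self-adjoint for this product. By \eqref{volt}, $i|k|\langle u\phi_k(t)\rangle=r_k(t)$. Hence $\partial_t\phi_k=-i|k|\mathsf H\phi_k$, that is, $\phi_k(t)=e^{-i|k|t\mathsf H}1$.

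Let $\nu$ be the spectral measure of the vector $1$. Its mass is $[1,1]=(1+\kappa)^{-1}$, and its second moment is $[u,u]=1$. Furthermore,
\[
r_k(t)=i|k|\,[\mathsf H\phi_k(t),1]=i|k|\int c\,e^{-i|k|ct}\,\nu(dc).
\]
The Laplace transform of \eqref{volt} therefore gives
\[
\int\frac c{c-z}\,\nu(dc)=\frac{W(z)}{1+\kappa W(z)},\qquad\operatorname{Im}z>0 .
\]
By Stieltjes inversion, $\nu$ has the density $\nu_k$ away from $0$. Letting $z\to0$ along the imaginary axis gives $\nu(\R\setminus\{0\})=(1+\kappa)^{-1}$, so there is no atom at $0$.

It follows that $r_k=-S_k'$, that $[\phi_k(t),\phi_k(s)]=S_k(t-s)$, and that $\langle\phi_k(t)\rangle=(1+\kappa)S_k(t)$. This proves (i). Taking $z=i$, where $0<W(i)<1$, we get
\[
\int\frac{\nu(dc)}{1+c^2}=\frac1{1+\kappa}-\frac1{W(i)^{-1}+\kappa}\le\frac C{(1+\kappa)^2},
\]
which completes (ii).
\end{proof}

\begin{lemma}\label{Ldiff}
Let $A$ be regular. Then the martingale problem for \eqref{gen} is well posed, and $\beta_{t_0}(V)<\infty$ almost surely.
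\end{lemma}
\begin{proof}
The drift and $A^{1/2}$ are locally Lipschitz, so there is a unique solution up to explosion. We have $A(v)v=a(|v|)v$ with $a$ positive and bounded. The radial function $f$ with $\nabla f=v/a(|v|)$ tends to infinity and satisfies $\CL f\le3$. This excludes explosion.

By continuity, $\beta_{t_0}(V)$ is finite if $V$ does not vanish and $X$ is injective on $[0,t_0]$. For $\theta_*=0$ this is clear, since $V_t$ is a positive multiple of $v_0$.

Let $\theta_*>0$. Then $V$ is a smooth elliptic diffusion in $\R^3$, so it does not hit $0$. For injectivity we may work on the event $\{\sup_{t\le t_0}|V_t|\le r\}$ and modify the coefficients to be constant outside a larger ball. The pair $(X,V)$ satisfies the parabolic H\"ormander condition uniformly, since $[\partial_{v_i},v\cdot\nabla_x]=\partial_{x_i}$. By \cite{KS} and the Markov property, for every $a>0$ the densities of $X_t-X_s$ are uniformly bounded for $a\le t-s\le t_0$.

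Suppose that $X_t=X_s$ with $t-s\ge2a$. Then a time grid of small mesh $h$ contains points $s',t'$ with $t'-s'\ge a$ and $|X_{t'}-X_{s'}|\le2rh$. The probability of this is at most $Ch^{-2}h^3$. Let $h\to0$, then $a\to0$ and $r\to\infty$.
\end{proof}

\end{document}
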